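\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\title{\huge The norm of polynomials in random elements of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Sp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\def\esp{\mathbb E}
\def\prob{\mathbb P}
\def\C{\mathbb C}
\def\K{\mathcal K}
\def\G{\mathbf G}
\def\etc{,\ldots ,}
\def\Mk{\mathrm{M}_k(\mathbb C)}
\def\pig{\pi_{\mathbf g}}
\newenvironment{step}[1]{\begin{quote}{\bf #1}\itshape}{\end{quote}}

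\begin{document}
\maketitle

\begin{center}
\begin{minipage}{14cm}
\begin{center}{\sc abstract:}\end{center}
{\sl Let $g_1\etc g_m$ be independent uniform elements of a large finite quasisimple group $G$ of Lie type and bounded rank, such as $\mathrm{SL}_2(\mathbb F_p)$. Consider a selfadjoint polynomial in $m$ unitaries on which each variable has little influence. We prove that its value at $\pi(g_1)\etc\pi(g_m)$ has no eigenvalue outside a small neighborhood of the spectrum predicted by free probability, simultaneously for all nontrivial irreducible representations $\pi$ of $G$. The number $m$ stays fixed as $|G|$ grows. In particular, the nontrivial eigenvalues of the random Cayley graph of $G$ are bounded by $2\sqrt{2m-1}+O(\log m)$, whose leading term is optimal. We also obtain the strong asymptotic freeness of sums of random group elements and deterministic matrices and, in every fixed degree, almost optimal bounds on the new eigenvalues of random Galois covers of graphs of large girth.}
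\end{minipage}
\end{center}

\section{Introduction and statement of result}

\noindent A sequence of families of matrices converges strongly when the normalized trace and the operator norm of every non commutative polynomial in these matrices converge. For independent GUE matrices, the convergence of traces is Voiculescu's asymptotic freeness theorem \cite{Voi}, and that of norms was proved in 2005 by Haagerup and Thorbj\o rnsen \cite{HT}. Male \cite{Male} showed that one can adjoin to the GUE matrices any strongly convergent family of deterministic matrices. Haar unitary matrices were treated by Collins and Male \cite{CM}, and uniform permutation matrices by Bordenave and Collins \cite{BC19}. The latter result contains Friedman's theorem \cite{Fri08}: the nontrivial eigenvalues of the graph generated by $m$ random permutations are bounded by $2\sqrt{2m-1}+o(1)$. By the Alon--Boppana bound, this cannot be improved.

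\medskip\noindent It is natural to ask how much randomness this phenomenon requires. The usual test is to take independent Haar elements $g_1\etc g_m$ of a group $G$, and to consider the matrices $\pi(g_1)\etc\pi(g_m)$ for a large irreducible representation $\pi$. For $G=\mathrm U(n)$ and $G=\mathrm S_n$, strong convergence has been proved for representations of dimension up to $\exp(n^c)$, for some $c>0$. This is the work of Bordenave and Collins \cite{BC24}, Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV,CGV}, Magee and de la Salle \cite{MdlS}, and Cassidy \cite{Cas}. In these models, the number of random parameters is still much larger than $\log\dim\pi$. To treat all the representations of a finite group is to treat its random Cayley graph, and this is an open problem; see the surveys \cite{Mag,vH}.

\medskip\noindent The most studied case is $G=\mathrm{SL}_2(\mathbb F_p)$. Here a random element carries about $3\log_2p$ bits, while the nontrivial irreducible representations have dimension of order $p$. The experiments of Lafferty and Rockmore \cite{LR} and of Rivin and Sardari \cite{RS} suggest that the bound $2\sqrt{2m-1}+o(1)$ still holds. In 2008, Bourgain and Gamburd \cite{BG} proved that these random Cayley graphs have a uniform spectral gap. Breuillard, Green, Guralnick and Tao \cite{BGGT15} extended this to all finite simple groups of Lie type of bounded rank. Both proofs rest on product theorems and give a gap far from the conjectured one. The optimal order $(2+o(1))\sqrt{2m}$ is known when $m$ exceeds a power of $\log|G|$, by the matrix concentration inequalities of Brailovskaya and van Handel \cite{BvH}, which sharpen the Alon--Roichman theorem \cite{AR}.

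\medskip\noindent We obtain the optimal leading term for a number of generators that does not depend on the group. Fix an integer $r\geq1$. Throughout, $G$ is a finite perfect group whose quotient $\bar G$ by its center is a simple group of Lie type of rank at most $r$. An event holds \emph{with high probability} if its probability tends to one as $|G|\to\infty$ in this class, all other data being fixed. We write $C_r$ for constants that depend only on $r$.

\begin{Th}[The spectrum of random Cayley graphs]\label{ThCayley}
Let $m\geq2$ and let $g_1\etc g_m$ be independent uniform elements of $G$. Consider the adjacency operator of the Cayley graph of $G$ with respect to $g_1^{\pm1}\etc g_m^{\pm1}$, restricted to the functions of mean zero. With high probability, all its eigenvalues $\mu$ satisfy
\begin{equation}
|\mu|\leq 2\sqrt{2m-1}+8\log_2m+C_r.
\end{equation}
\end{Th}

\noindent The error term has the same form as in Friedman's 1991 bound for random permutations \cite{Fri91}. Theorem \ref{ThCayley} is a special case of a result on arbitrary polynomials, for which we need some definitions. Let $\Gamma$ be the free group on $u_1\etc u_m$, let $\lambda$ be its regular representation and let $\tau$ be its canonical trace. Thus $\lambda(u_1)\etc\lambda(u_m)$ are free Haar unitaries. All representations are unitary.

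\begin{Def} Let $h=\sum_w h_w\otimes w$ be an element of $\Mk\otimes\C[\Gamma]$. For a representation $\sigma$ of $\Gamma$, set $\sigma(h)=\sum_wh_w\otimes\sigma(w)$.
\begin{enumerate}
\item We denote by $\|h\|_1$ the operator norm of the $k\times k$ matrix with entries $\sum_w|(h_w)_{a,b}|$. This is a submultiplicative norm, and $\|\sigma(h)\|\leq\|h\|_1$ for all $\sigma$.
\item If $h$ is selfadjoint, the excess of $\sigma$ is
$$e(\sigma)=\max_{x\in\Spec\sigma(h)}\dist\big(x,\Spec\lambda(h)\big).$$
For a cutoff $E\in(0,\infty]$, we set $e_E(\sigma)=\min(e(\sigma),E)$.
\item Two representations of $\Gamma$ are neighbors if they act on the same Hilbert space, of any dimension, and agree on all the generators except possibly one.
\end{enumerate}
\end{Def}

\noindent Let $\mathbf g=(g_1\etc g_m)$ be uniform in $G^m$. For a representation $\pi$ of $G$, let $\pig$ be the representation of $\Gamma$ given by $u_t\mapsto\pi(g_t)$. Our main result is the following.

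\begin{Th}[No eigenvalues far from the free spectrum]\label{MainTh}
Let $h\in\Mk\otimes\C[\Gamma]$ be selfadjoint, let $E\in(0,\infty]$ and let $0<s\leq\Delta$. Assume the following.
\begin{enumerate}
\item{\bf Size:} $\|h\|_1\leq\Delta$.
\item{\bf Bounded differences:} $|e_E(\sigma)-e_E(\sigma')|\leq s$ for all neighbors $\sigma,\sigma'$.
\end{enumerate}
Then, with high probability, every nontrivial irreducible representation $\pi$ of $G$ satisfies
\begin{equation}\label{MainEq}
e_E(\pig)\leq s\,\Big(2\log_2\frac\Delta s+C_r\Big).
\end{equation}
\end{Th}

\noindent The bound depends on $m$, $k$ and the degree of $h$ only through $s$ and $\Delta$. To get Theorem \ref{ThCayley}, take $h=\sum_t(u_t+u_t^{-1})$, $E=\infty$, $s=4$ and $\Delta=2m$, and recall that $\|\lambda(h)\|=2\sqrt{2m-1}$.

\medskip\noindent We do not prove that $e(\pig)$ tends to zero for every fixed $h$. In particular, the conjectured bound $2\sqrt{2m-1}+o(1)$ at fixed $m$ remains open, and our method does not cover alternating groups or groups of unbounded rank. The error in (\ref{MainEq}) does tend to zero in each of the models of the next section.

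\medskip\noindent{\bf Organization of the paper:} Section \ref{Applications} states three applications. Section \ref{Strategy} divides the proof of Theorem \ref{MainTh} into five steps, which are carried out in Sections \ref{Sec1} to \ref{Sec5}. The applications are proved in Section \ref{SecCor}.

\section{Applications}\label{Applications}

\noindent In this section, the elements $g_{\bullet}$ with distinct indices are independent and uniform in $G$. The matrix units are denoted by $\epsilon_{a,b}$.

\subsection{Sums of group elements and deterministic matrices}
The first application is the analogue of Male's theorem \cite{Male}. Let $n=n_N$ and $l=l_N$ be positive integers with $nl\to\infty$ as $N\to\infty$. For $j=1\etc p$, we replace the GUE matrices by
\begin{equation}\label{DefX}
X_j^{(N)}=\frac1{\sqrt{2nl}}\sum_{a,b=1}^n\sum_{i=1}^l\Big(\epsilon_{a,b}\otimes\pi(g_{j,a,b,i})+\epsilon_{b,a}\otimes\pi(g_{j,a,b,i})^*\Big).
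\end{equation}

\begin{Cor}[Strong asymptotic freeness]\label{CorFree}
Let $\mathbf Y_N$ be a finite family of deterministic $n_N\times n_N$ matrices. Assume that it converges strongly to a family $\mathbf y$ in a $\mathcal C^*$-probability space with a faithful trace. Let $\mathbf x=(x_1\etc x_p)$ be a free semicircular system in this space, free from $\mathbf y$. Let $P$ be a non commutative polynomial and let $\varepsilon>0$. Then, for each fixed $N$ large enough, with high probability every nontrivial irreducible $\pi$ satisfies
$$\Big|\ \big\|P(\mathbf X_N,\mathbf Y_N\otimes\mathbf 1,\mathbf Y_N^*\otimes\mathbf 1)\big\|-\big\|P(\mathbf x,\mathbf y,\mathbf y^*)\big\|\ \Big|\leq\varepsilon.$$
The same holds with normalized traces in place of norms.
\end{Cor}

\noindent The case $n=1$ is a central limit theorem in operator norm for sums of random elements in the group algebra of $G$. The number of terms needed for a given accuracy does not depend on $|G|$.

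\subsection{Galois covers of graphs}
Let $\mathcal B$ be a finite connected graph with vertex set $V$, and orient its edges. The random $G$-cover of $\mathcal B$ has vertex set $V\times G$. For each edge $f$ from $a$ to $b$ and each $z\in G$, it has an edge between $(a,z)$ and $(b,g_fz)$. Its new eigenvalues are those of its adjacency operator on the functions with mean zero on every fiber.

\begin{Cor}[Galois covers]\label{CorCover}
Assume that $\mathcal B$ has degrees at most $d$ and girth at least $\gamma\geq2$. With high probability, every new eigenvalue of the random $G$-cover lies within $C_r\,d\,(\log\gamma)/\gamma$ of the spectrum of the universal covering tree of $\mathcal B$.
\end{Cor}

\noindent For double covers, bounds of this kind are proved in \cite{MOP,OW} under a condition on short cycles that grows with the size of the graph. Here no relation is required between $\gamma$ and the sizes of $\mathcal B$ and of the cover.

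For $d\geq3$ and $\varepsilon>0$, there are $d$-regular graphs $\mathcal B$ of arbitrarily large girth whose nontrivial eigenvalues are bounded by $2\sqrt{d-1}+\varepsilon$. This follows from \cite{Fri08}, since a large random regular graph has girth at least $\gamma$ with probability bounded away from zero. The group $G$ acts on the cover by right multiplication. Hence \emph{in every degree $d\geq3$ there are arbitrarily large graphs satisfying this bound whose automorphism groups have at most $C(d,\varepsilon)$ orbits on the vertices}.

\subsection{Representations of a fixed free group}
Let the free group on $v_1\etc v_d$ act on a finite set $V$. Assume that no nontrivial word of length less than $\gamma$ has a fixed point, where $\gamma\geq2$. Consider the unitary matrices
\begin{equation}\label{DefU}
U_i=\sum_{a\in V}\epsilon_{v_ia,a}\otimes\pi(g_{i,a}),\qquad i=1\etc d.
\end{equation}

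\begin{Cor}[Free Haar unitaries]\label{CorUnit}
Let $\mathbf v$ be a family of $d$ free Haar unitaries in the reduced $\mathcal C^*$-algebra of this free group. For every polynomial $P$ there is a constant $C$, depending only on $P$ and $r$, such that with high probability every nontrivial irreducible $\pi$ satisfies
$$\big|\ \|P(\mathbf U,\mathbf U^*)\|-\|P(\mathbf v,\mathbf v^*)\|\ \big|\leq C\,\frac{\log\gamma}\gamma.$$
\end{Cor}

\noindent Thus the matrices (\ref{DefU}) converge strongly when $|G|\to\infty$ and then $\gamma\to\infty$.

\section{The strategy of proof}\label{Strategy}

\noindent Until the end of Section \ref{Sec5}, we fix $h,E,s,\Delta$ as in Theorem \ref{MainTh}, and $|G|$ is assumed to be large. The letter $\pi$ denotes a nontrivial irreducible representation of $G$. Constants $C$ may depend on all the fixed data, but not on $G$, $\pi$ or $\mathbf g$. Their size is irrelevant, because they are compared with powers of $|G|$. The exponents $\alpha,\beta>0$ depend only on $r$.

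We use the following two known facts, for a suitable $\alpha$.
\begin{enumerate}
\item[(G1)] One has $\dim\pi\geq|G|^\alpha$ (Landazuri and Seitz \cite{LS}), and $|\Tr\pi(z)|\leq|G|^{-\alpha}\dim\pi$ for every non central $z\in G$ (Gluck \cite{Glu}).
\item[(G2)] For a nontrivial word $w\in\Gamma$ of length $|w|$, the element $w(\mathbf g)$ is central with probability at most $C|w|\,|G|^{-\alpha}$.
\end{enumerate}
Fact (G2) is the usual girth estimate \cite{GHSSV}. By Borel's theorem \cite{Bor}, the centrality of $w$ implies a nontrivial polynomial equation of degree $O(|w|)$ on the ambient algebraic group. By \cite[Section 5]{BGGT15}, such an equation of degree $\ell$ in one group variable holds on a proportion at most $C\ell|G|^{-\alpha}$ of the finite group, and one applies this to each variable in turn. The two facts give
\begin{equation}\label{Char}
\esp\big[\theta(w)\big]\leq C|w|\,|G|^{-\alpha}\quad\text{for }w\neq1,\qquad\text{where }\ \theta(w)=\max_\pi\frac{|\Tr\pig(w)|}{\dim\pi}.
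\end{equation}
The convergence of traces and the lower bound on norms follow.

\begin{Prop}\label{PropLower}
Let $z\in\Mk\otimes\C[\Gamma]$ and $\varepsilon>0$. With high probability, for all $\pi$, the normalized trace of $\pig(z)$ is within $\varepsilon$ of $(\frac1k\Tr\otimes\tau)(z)$, and $\|\pig(z)\|\geq\|\lambda(z)\|-\varepsilon$.
\end{Prop}
\begin{proof} The first claim follows from (\ref{Char}). For the second, apply the first to $(z^*z)^j$ with $j$ large and fixed, and use that $\tau$ is faithful on the reduced $\mathcal C^*$-algebra.
\end{proof}

\noindent Estimate (\ref{Char}) only controls moments of order $c\log|G|$ for a small $c$. This shows that outliers are rare, but it cannot show that there are none. To go further, we replace the free unitaries by the matrices $\pi(g_t)$ one at a time, as in Lindeberg's method. A new random element moves the space of existing outliers far from itself. We deduce that, when the distance to the free spectrum increases by $s$, the proportion of outliers is squared or divided by a fixed power of $|G|$. After a few such steps, less than one outlier is left.

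\medskip\noindent Let $\Gamma_t$ be the subgroup generated by $u_1\etc u_t$, and let $\mathcal C^*(\Gamma_t)$ be its \emph{full} $\mathcal C^*$-algebra. These algebras increase with $t$. For a representation $\sigma$ of $\Gamma_t$, let $\Ind_t\sigma$ be the induced representation of $\Gamma$. Let $\K$ be the algebra of compact operators on $\ell^2(\mathbb N)$. We still write $\sigma$ for $\mathrm{id}\otimes\sigma$ and for the restrictions of $\sigma$ to subgroups. Set
$$\Sigma=\Spec\lambda(h),\qquad\phi(x)=\min\big(\dist(x,\Sigma),E\big),\qquad A=\phi(h)\in\Mk\otimes\mathcal C^*(\Gamma).$$
Then $\lambda(A)=0$, and $\|\sigma(A)\|=e_E(\sigma)$ for every representation $\sigma$ of $\Gamma$.

\begin{step}{Step 1. Interpolation by induced representations:}
There are positive elements $A_t\in\K\otimes\mathcal C^*(\Gamma_t)$, for $0\leq t\leq m$, with the following properties. For every representation $\sigma$ of $\Gamma_t$, the operator $\sigma(A_t)$ is unitarily equivalent to $(\Ind_t\sigma)(A)$, up to a zero summand. If $t\geq1$, then
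\begin{equation}\label{EqStep1}
\|\sigma(A_t)\|\leq\|\sigma(A_{t-1})\|+s.
\end{equation}
\end{step}

\noindent For a finite dimensional $\sigma$ and $x>0$, let $N_t(\sigma,x)$ be the number of eigenvalues of the compact operator $\sigma(A_t)$ that are larger than $x$. Since $A_0=0$, one has $N_0=0$. The number $N_m$ counts the outliers of $\sigma(h)$. The next step is deterministic.

\begin{step}{Step 2. Adding one generator:}
Let $1\leq t\leq m$ and $x,\eta>0$. There are a constant $C$, a positive element $\omega\in\mathcal C^*(\Gamma_{t-1})$ and a finite set $S\subset\Gamma_t\smallsetminus\Gamma_{t-1}$ such that, for every finite dimensional representation $\sigma$ of $\Gamma_t$,
\begin{align}
\rank\sigma(\omega)&\leq C\,N_{t-1}(\sigma,x),\label{Eq2a}\\
N_t(\sigma,x+s+\eta)&\leq C\,N_{t-1}(\sigma,x),\label{Eq2b}\\
N_t(\sigma,x+s+\eta)&\leq N_{t-1}(\sigma,x+s)+C\sum_{v\in S}\Tr\sigma(\omega v\omega v^{-1}).\label{Eq2c}
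\end{align}
\end{step}

\begin{step}{Step 3. Outliers are rare:}
With high probability, for all $\pi$ and all $t$,
\begin{equation}\label{EqStep3}
N_t(\pig,s)\leq|G|^{-\alpha s^2/(12\Delta^2)}\,\dim\pi.
\end{equation}
\end{step}

\noindent This is a density estimate in the tradition of Sarnak and Xue \cite{SX}. For the adjacency operator of $\mathrm{SL}_2(\mathbb F_p)$, see \cite{RS}.

\begin{step}{Step 4. A word in a new generator is mixing:}
There is $\beta\in(0,\alpha/12]$, depending only on $r$, with the following property. For every $v\in\Gamma_t\smallsetminus\Gamma_{t-1}$ there is an event $\Omega_v$ of high probability, determined by $g_1\etc g_{t-1}$, on which
\begin{equation}\label{EqStep4}
\prob_{g_t}\Big(\Tr\big[H\pig(v)H\pig(v)^*\big]>\frac{(\Tr H)^2}{\dim\pi}+|G|^{-\beta}\Tr H^2\Big)\leq2|G|^{-2\beta}
\end{equation}
for every $\pi$ and every Hermitian matrix $H$. Here $\prob_{g_t}$ is the probability over $g_t$ alone.
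\end{step}

\noindent It is essential that $\beta$ does not depend on $v$, since we have no control on the words produced by Step 2.

\begin{step}{Step 5. From rare outliers to no outliers:}
The previous steps imply {\rm(\ref{MainEq})}.
\end{step}

\section{Proof of Step 1: interpolation by induced representations}\label{Sec1}

\noindent Let $R_t$ be the set of reduced words, including the empty word, that do not end with one of the letters $u_1^{\pm1}\etc u_t^{\pm1}$. It is a set of representatives of $\Gamma/\Gamma_t$. If $\sigma$ acts on $\mathcal H$, then $\Ind_t\sigma$ acts on $\ell^2(R_t)\otimes\mathcal H$ by
\begin{equation}\label{DefInd}
(\Ind_t\sigma)(w)(\delta_v\otimes\xi)=\delta_{v'}\otimes\sigma(w')\xi,\qquad\text{where }wv=v'w',\ v'\in R_t,\ w'\in\Gamma_t.
\end{equation}
Let $P_\ell$ be the projection onto the coordinates $v$ of length at most $\ell$.

\begin{Lem}[Localization of the outliers]\label{LemLoc}
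For every $\eta>0$, there are an integer $\ell$ and a finite matrix $M$ over $\C[\Gamma_t]$ such that, for all $\sigma$,
$$\big\|(\Ind_t\sigma)(A)(1-P_\ell)\big\|\leq2\eta,\qquad\big\|(\Ind_t\sigma)(A)-\sigma(M)\big\|\leq3\eta.$$
\end{Lem}
\begin{proof} Choose a selfadjoint $z\in\Mk\otimes\C[\Gamma]$ with $\|A-z\|\leq\eta$, and let $\ell$ bound the lengths of its words. Since $\lambda(A)=0$, one has $\|\lambda(z)\|\leq\eta$.

If $|w|\leq\ell<|v|$, then $wv$ has the same last letter as $v$, so that $w'=1$ in (\ref{DefInd}). On the range of $1-P_\ell$, the operator $(\Ind_t\sigma)(z)$ is therefore a restriction of $\lambda(z)\otimes\mathbf 1$, and it has norm at most $\eta$. This gives the first bound. It also shows that $(\Ind_t\sigma)(z)$ is within $2\eta$ of its compression by $P_\ell$. By (\ref{DefInd}), this compression is $\sigma(M)$ for a finite matrix $M$ over $\C[\Gamma_t]$ that does not depend on $\sigma$.
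\end{proof}

\noindent As $\eta\to0$, the matrices $M$ form a Cauchy family in $\K(\C^k\otimes\ell^2(R_t))\otimes\mathcal C^*(\Gamma_t)$. We define $A_t$ as their limit, after embedding $\C^k\otimes\ell^2(R_t)$ isometrically in $\ell^2(\mathbb N)$.

\medskip\noindent It remains to prove (\ref{EqStep1}). Let $\Gamma'$ be the subgroup generated by the $u_i$ with $i\neq t$. We compare the restrictions of $\Ind_t\sigma$ and $\Ind_{t-1}\sigma$ to $\Gamma'$. The sets $R_t$ and $R_{t-1}$ contain the same words without the letters $u_t^{\pm1}$. The corresponding subspace is $\Gamma'$-invariant in both representations, and the two actions on it coincide.

On the words that contain $u_t^{\pm1}$, left multiplication by $\Gamma'$ does not change the last letter. Hence $\Gamma'$ permutes these words freely, with $w'=1$ in (\ref{DefInd}). The complementary subspace thus carries, in both cases, a multiple (possibly zero) of the regular representation of $\Gamma'$.

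Add to both representations a sufficiently large infinite multiple of $\lambda$, which does not change their excess. Their restrictions to $\Gamma'$ are now equivalent, so they become neighbors after a unitary conjugation. The second assumption of Theorem \ref{MainTh} gives $e_E(\Ind_t\sigma)\leq e_E(\Ind_{t-1}\sigma)+s$, which is (\ref{EqStep1}). \qed

\section{Proof of Step 2: adding one generator}\label{Sec2}

\noindent We work in the algebra $\mathcal A=\K\otimes\mathcal C^*(\Gamma_t)$, with the two positive elements
$$B=(A_{t-1}-x)_+,\qquad Z=(A_t-x-s)_+.$$
The following lemma says that the new outliers factor through the old ones.

\begin{Lem}\label{LemFact} There are an integer $n$ and elements $c_1\etc c_q$ of $\mathrm M_n(\C)\otimes\C[\Gamma_t]\subset\mathcal A$ such that
$$\Big\|Z-\sum_{j=1}^qc_jBc_j^*\Big\|\leq\eta/3.$$
\end{Lem}
\begin{proof} Every irreducible representation of $\mathcal A$ is of the form $\mathrm{id}\otimes\sigma$. If it vanishes on $B$, then $\|\sigma(A_{t-1})\|\leq x$. By (\ref{EqStep1}), $\|\sigma(A_t)\|\leq x+s$, so it also vanishes on $Z$. Hence $Z$ belongs to the closed ideal generated by $B$.

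The rest of the argument is standard. The element $Z^{1/2}$ is a limit of finite sums $F=\sum_ja_jBb_j$. For such a sum, $FF^*\leq H:=C\sum_ja_jBa_j^*$ for some $C$. For $\delta>0$, set $y=(FF^*)^{1/2}(H+\delta)^{-1/2}$. Then $\|y\|\leq1$ and $FF^*-yHy^*=\delta yy^*$. So $Z$ is a limit of sums $\sum_jc_jBc_j^*$ with $c_j\in\mathcal A$, and we conclude by density.
\end{proof}

\noindent Let $T$ be the row $(c_1B^{1/2}\etc c_qB^{1/2})$, so that $\|Z-TT^*\|\leq\eta/3$. For a selfadjoint operator $H$, let $\mathbf n(H,y)$ be the dimension of its spectral subspace for $(y,\infty)$. By the min-max principle,
\begin{equation}\label{Count1}
N_t(\sigma,x+s+\eta)=\mathbf n\big(\sigma(Z),\eta\big)\leq\mathbf n\big(\sigma(TT^*),2\eta/3\big)=\mathbf n\big(\sigma(T^*T),2\eta/3\big).
\end{equation}
Since $\sigma(B)$ has rank $N_{t-1}(\sigma,x)$, this proves (\ref{Eq2b}).

The entries of $T^*T$ are the $B^{1/2}c_i^*c_jB^{1/2}$. They are finite linear combinations of elements
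\begin{equation}\label{Terms}
B^{1/2}(\epsilon_{a,b}\otimes v)B^{1/2},\qquad a,b\leq n,\quad v\in\Gamma_t.
\end{equation}
Write $T^*T=M_0+M_1$, where $M_0$ collects the terms with $v\in\Gamma_{t-1}$. Both parts are selfadjoint. Let $S$ be the set of words $v$ that occur in $M_1$. By Weyl's inequality,
\begin{equation}\label{Count2}
\mathbf n\big(\sigma(T^*T),2\eta/3\big)\leq\mathbf n\big(\sigma(M_0),\eta/3\big)+9\eta^{-2}\,\|\sigma(M_1)\|_{HS}^2.
\end{equation}

\medskip\noindent{\bf The first term.} Let $\sigma'$ be the representation of $\Gamma_t$ induced from the restriction of $\sigma$ to $\Gamma_{t-1}$. Its fiber over the trivial coset is invariant under $\Gamma_{t-1}$, which acts there by $\sigma$. Each $v\notin\Gamma_{t-1}$ sends this fiber to an orthogonal one. Since $B\in\K\otimes\mathcal C^*(\Gamma_{t-1})$, the compression of $\sigma'(T^*T)$ to this fiber is $\sigma(M_0)$. Therefore
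$$\mathbf n\big(\sigma(M_0),\eta/3\big)\leq\mathbf n\big(\sigma'(T^*T),\eta/3\big)=\mathbf n\big(\sigma'(TT^*),\eta/3\big)\leq\rank\sigma'(Z).$$
By induction in stages, $\Ind_t\sigma'$ is equivalent to $\Ind_{t-1}\sigma$. So $\sigma'(A_t)$ and $\sigma(A_{t-1})$ are unitarily equivalent up to zero summands, and $\rank\sigma'(Z)=N_{t-1}(\sigma,x+s)$.

\medskip\noindent{\bf The second term.} Let $B_{a,a}\in\mathcal C^*(\Gamma_{t-1})$ be the diagonal entries of $B$, and set $\omega=\sum_{a\leq n}B_{a,a}$. Each $\sigma(B_{a,a})$ is a compression of $\sigma(B)$, which proves (\ref{Eq2a}). The image under $\sigma$ of the element (\ref{Terms}) has squared Hilbert--Schmidt norm
$$\Tr\sigma\big(B_{a,a}\,v\,B_{b,b}\,v^{-1}\big)\leq\Tr\sigma(\omega v\omega v^{-1}).$$
Hence $\|\sigma(M_1)\|_{HS}^2\leq C\sum_{v\in S}\Tr\sigma(\omega v\omega v^{-1})$. With (\ref{Count1}) and (\ref{Count2}), this proves (\ref{Eq2c}). \qed

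\section{Proof of Step 3: outliers are rare}\label{Sec3}

\noindent Fix $t$ and write $\rho=\Ind_t\pig$. Let $\Pi$ be the spectral projection of $\rho(A)$ for $(s,\infty)$, whose rank is $N_t(\pig,s)$. Lemma \ref{LemLoc} with $\eta=s/4$ gives an integer $\ell$ such that $\|(1-P_\ell)\Pi\|\leq1/2$. Hence
\begin{equation}\label{Dens1}
N_t(\pig,s)\leq2\Tr\big[P_\ell\,\Pi\,P_\ell\big].
\end{equation}

We dominate $\Pi$ by a polynomial in $\rho(h)$. Let $O$ be the set of points of $[-\Delta,\Delta]$ at distance at least $s$ from $\Sigma$, and let $O'$ be a finite $s/2$-dense subset of $O$. Set
$$f(x)=\sum_{y\in O'}\bigg(\frac{1-(x-y)^2/(4\Delta^2)}{1-s^2/(16\Delta^2)}\bigg)^n,\qquad n=\Big\lfloor\frac\alpha2\log|G|\Big\rfloor.$$
Then $f\geq0$ on $[-\Delta,\Delta]$ and $f\geq1$ on $O$, so that $\Pi\leq\rho(f(h))$. Moreover,
\begin{equation}\label{Dens2}
\sup_\Sigma f\leq C\exp\Big(-\frac{3ns^2}{16\Delta^2}\Big),\qquad\|f(h)\|_1\leq C\Big(\frac{32}{15}\Big)^n\leq C|G|^{\alpha/2}.
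\end{equation}
Write $f(h)=\sum_wf_w\otimes w$. The words that occur have length at most $Cn$. By (\ref{DefInd}) and the invariance of characters under conjugation,
$$\Tr\big[P_\ell\,\rho(f(h))\,P_\ell\big]=\sum_{v\in R_t,\ |v|\leq\ell}\ \ \sum_{w\in v\Gamma_tv^{-1}}\Tr(f_w)\,\Tr\pig(w).$$
For the empty word one has $\Tr f_1=(\Tr\otimes\tau)(f(h))\leq k\sup_\Sigma f$. Hence, by (\ref{Dens1}) and (\ref{Dens2}),
$$\max_\pi\frac{N_t(\pig,s)}{\dim\pi}\leq C|G|^{-3\alpha s^2/(32\Delta^2)}+C\sum_{w\neq1}|\Tr f_w|\,\theta(w).$$
One has $\sum_w|\Tr f_w|\leq k\|f(h)\|_1$. By (\ref{Char}) and (\ref{Dens2}), the last term has expectation at most $C|G|^{-\alpha/2}\log|G|$. It is therefore at most $|G|^{-\alpha/4}$ with high probability. Since $3/32>1/12$ and $s\leq\Delta$, we obtain (\ref{EqStep3}). \qed

\section{Proof of Step 4: a word in a new generator is mixing}\label{Sec4}

\noindent The center of $G$ has bounded order. The simple group $\bar G$ is naturally a subgroup of a simple adjoint algebraic group $\G$ over $\overline{\mathbb F}_p$, whose dimension $D$ is bounded in terms of $r$. We need two more known facts.
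\begin{enumerate}
\item[(G3)] Let $X\subset\G^n$ be a constructible set of bounded complexity, that is, defined by a bounded number of equations and inequations of bounded degree. Then $|X\cap\bar G^n|\leq C|\bar G|^{\dim X/D}$, where $C$ depends only on $r$, $n$ and the bound on the complexity (Larsen and Pink \cite[Sections 3 and 4]{LP}).
\item[(G4)] Over a large enough algebraically closed extension of $\overline{\mathbb F}_p$, the group $\G$ contains a non abelian free subgroup in which any two non commuting elements generate a Zariski dense subgroup of $\G$ (\cite{BGGT12}, completed in \cite{BGGT15}; see also \cite{BGL}).
\end{enumerate}
Outside the Suzuki and Ree families, (G3) is the elementary upper bound on the number of points of a variety over a finite field. For $\G=\mathrm{PGL}_2$, every non abelian free subgroup satisfies (G4), since proper closed subgroups are virtually solvable.

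\medskip\noindent Fix $v\in\Gamma_t\smallsetminus\Gamma_{t-1}$. We write it as $v(y,x)$, where $y$ stands for the first $t-1$ variables and $x$ for the last one. For $\mathbf x=(x_1\etc x_{2D})$, set
$$W(y,\mathbf x)=\prod_{j=1}^Dv(y,x_{2j-1})\,v(y,x_{2j})^{-1}.$$

\begin{Lem}\label{LemDom} The morphism $\Psi:(y,\mathbf x)\mapsto\big(y,W(y,\mathbf x)\big)$ from $\G^{t-1+2D}$ to $\G^t$ is dominant.
\end{Lem}
\begin{proof} We may extend the field as in (G4). Choose elements $y_1\etc y_{t-1},x_1,x_2,x_3$ of the subgroup given by (G4) that freely generate a free group. For this $y$, let
$$Q=\big\{v(y,x)v(y,x')^{-1}\ \big|\ x,x'\in\G\big\}.$$
This set is irreducible, symmetric and contains $1$. The closures of the sets $Q^j$ are irreducible, and their dimensions increase strictly until the sequence becomes stationary. Hence the closure of $Q^D$ is a subgroup of $\G$.

Write the reduced word $v$ as $w\tilde vw'$, where $w,w'\in\Gamma_{t-1}$ and $\tilde v$ begins and ends with a letter $u_t^{\pm1}$. Set $\tilde v_i=\tilde v(y,x_i)$. Then $Q$ contains the conjugates by $w(y)$ of $\tilde v_1\tilde v_2^{-1}$ and of $\tilde v_1\tilde v_3^{-1}$. These two elements do not commute, because their two products are reduced as written and end with different letters. By (G4), the set $Q^D$ is dense, that is, $W(y,\cdot)$ is dominant.

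It follows that $\Psi$ has a nonempty fiber of dimension $(2D-1)D$. By the theorem on the dimension of fibers, the image of $\Psi$ has dimension at least $tD$.
\end{proof}

\begin{Lem}\label{LemMix} For $\beta>0$ small enough in terms of $r$, with high probability over $y=(g_1\etc g_{t-1})$, every nontrivial irreducible representation $\rho$ of $\bar G$ satisfies
\begin{equation}\label{EqMix}
\big\|\esp_{g_t}\big[\rho(v(y,g_t))\big]\big\|\leq|G|^{-4\beta}.
\end{equation}
\end{Lem}
\begin{proof} We work in $\bar G$. Let $X$ be the set of points at which the fiber of $\Psi$ has local dimension larger than $(2D-1)D$. It is closed, and it is a proper subset by Lemma \ref{LemDom}. The group $\G$ and the map $\Psi$ are defined over $\mathbb Z$, and only finitely many root systems occur. So $X$ and the sets $\Psi^{-1}(y,z)\smallsetminus X$ have complexity bounded in terms of $r$ and $v$.

Let $\mathbf x$ be uniform in $\bar G^{2D}$, and set
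$$\delta(y)=\prob_{\mathbf x}\big((y,\mathbf x)\in X\big),\qquad\nu_y(z)=\prob_{\mathbf x}\big((y,\mathbf x)\notin X,\ W(y,\mathbf x)=z\big).$$
By (G3), one has $\esp[\delta(y)]\leq C|G|^{-1/D}$, and $\nu_y(z)\leq C/|\bar G|$ for all $y$ and $z$. The Plancherel formula gives
$$\dim\rho\ \Big\|\sum_z\nu_y(z)\rho(z)\Big\|^2\leq|\bar G|\sum_z\nu_y(z)^2\leq C.$$
Let $\Phi$ be the expectation in (\ref{EqMix}). Then $\esp_{\mathbf x}[\rho(W(y,\mathbf x))]=(\Phi\Phi^*)^D$. By (G1),
$$\|\Phi\|^{2D}\leq C|G|^{-\alpha/2}+\delta(y).$$
The right hand side does not depend on $\rho$. Markov's inequality proves the lemma as soon as $8D\beta<\min(\alpha/2,1/D)$.
\end{proof}

\begin{proof}[Proof of Step 4] Take such a $\beta$ with $\beta\leq\alpha/12$, and let $\Omega_v$ be the event of Lemma \ref{LemMix}. Let $H_0$ be the traceless part of $H$. For $z\in G$,
$$\Tr\big[H\pi(z)H\pi(z)^*\big]=\frac{(\Tr H)^2}{\dim\pi}+\psi(z),\qquad\text{where }\ \psi(z)=\Tr\big[H_0\pi(z)H_0\pi(z)^*\big].$$
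The function $\psi$ is a coefficient of the action of $\bar G$ by conjugation on traceless matrices. By Schur's lemma, this action has no nonzero invariant vector. Decomposing it into irreducible representations, we write $\psi=\sum_jp_j\psi_j$. Here $p_j\geq0$, $\sum_jp_j\leq\Tr H^2$, and $\psi_j$ is the coefficient of a unit vector in a nontrivial irreducible representation. By the orthogonality relations and (G1), the mean of $|\psi|^2$ over $\bar G$ is at most $|G|^{-\alpha}(\Tr H^2)^2$.

The function $|\psi|^2$ is itself a coefficient of a representation of $\bar G$, for the vector $H_0\otimes\overline{H_0}$. We separate the invariant part of this vector, and apply (\ref{EqMix}) to the rest. On $\Omega_v$, this gives
$$\esp_{g_t}\big[|\psi(v(\mathbf g))|^2\big]\leq\big(|G|^{-\alpha}+|G|^{-4\beta}\big)(\Tr H^2)^2\leq2|G|^{-4\beta}(\Tr H^2)^2.$$
Markov's inequality yields (\ref{EqStep4}).
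\end{proof}

\section{Proof of Step 5: from rare outliers to no outliers}\label{Sec5}

\noindent Set
$$J=\Big\lceil2\log_2\frac\Delta s\Big\rceil+\Big\lceil\frac1\beta\Big\rceil,\qquad L=\Big\lceil\frac2\beta\Big\rceil,\qquad x_{i,t}=\Big(i+1+\frac tm\Big)s,\qquad n_t(i)=\frac{N_t(\pig,x_{i,t})}{\dim\pi}.$$
For $1\leq t\leq m$ and $0\leq i\leq J+L$, apply Step 2 with $x=x_{i,t-1}$ and $\eta=s/m$. This gives elements $\omega_{i,t}$ and finite sets $S_{i,t}$, none of which depends on $G$. Note that $x+s=x_{i+1,t-1}$ and $x+s+\eta=x_{i+1,t}$. Let $\Omega_t$ be the intersection of the events $\Omega_v$ over $v\in\bigcup_iS_{i,t}$.

The failure probability in (\ref{EqStep4}) is too large for a union bound over all $\pi$. We therefore allow each $\pi$ a bounded number of failures. Say that the time $t$ is \emph{bad} for $\pi$ if $\Omega_t$ holds and the event in (\ref{EqStep4}) occurs for $H=\pig(\omega_{i,t})$, for some $i$ and some $v\in S_{i,t}$.

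\begin{Lem}\label{LemBad} With high probability, every $\pi$ has fewer than $L$ bad times.
\end{Lem}
\begin{proof} The event $\Omega_t$ and the matrices $\pig(\omega_{i,t})$ are determined by $g_1\etc g_{t-1}$. By Step 4, conditionally on these elements, the time $t$ is bad with probability at most $C|G|^{-2\beta}\leq|G|^{-\beta}$. Whether $t$ is bad is determined by $g_1\etc g_t$. So $L$ given times are all bad for $\pi$ with probability at most $|G|^{-\beta L}\leq|G|^{-2}$. There are at most $2^m$ choices for these times and at most $|G|$ choices for $\pi$.
\end{proof}

\noindent From now on, assume that (\ref{EqStep3}), all the events $\Omega_t$ and the conclusion of Lemma \ref{LemBad} hold. Fix $\pi$. At every time $t$, inequality (\ref{Eq2b}) gives
\begin{equation}\label{RecBad}
n_t(i+1)\leq C\,n_{t-1}(i).
\end{equation}
The matrix $H=\pig(\omega_{i,t})$ has bounded norm. By (\ref{Eq2a}), both $\Tr H$ and $\Tr H^2$ are at most $C\,n_{t-1}(i)\dim\pi$. If $t$ is not bad, inequality (\ref{Eq2c}) thus gives
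\begin{equation}\label{RecGood}
n_t(i+1)\leq n_{t-1}(i+1)+C\,n_{t-1}(i)\,\big(n_{t-1}(i)+|G|^{-\beta}\big).
\end{equation}

Let $b_t<L$ be the number of bad times among $1\etc t$. Define
$$\kappa_0=\beta s^2/\Delta^2,\qquad\kappa_{j+1}=\kappa_j+\min(\kappa_j,\beta).$$
We claim that
\begin{equation}\label{Claim}
n_t(j+b_t)\leq C|G|^{-\kappa_j}\qquad\text{for }0\leq j\leq J\text{ and }0\leq t\leq m.
\end{equation}
For $j=0$ this follows from (\ref{EqStep3}), since $x_{i,t}\geq s$ and $\beta\leq\alpha/12$. Assume the claim for some $j<J$ and all $t$. We prove it for $j+1$ by induction on $t$, starting from $n_0=0$. If $t$ is bad, then $b_t=b_{t-1}+1$, and (\ref{RecBad}) gives
$$n_t(j+1+b_t)\leq C\,n_{t-1}(j+1+b_{t-1}).$$
Otherwise $b_t=b_{t-1}$, and (\ref{RecGood}) together with the claim for $j$ gives
$$n_t(j+1+b_t)\leq n_{t-1}(j+1+b_{t-1})+C|G|^{-\kappa_{j+1}}.$$
The number of induction steps does not depend on $G$, so (\ref{Claim}) is proved.

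\medskip\noindent The sequence $\kappa_j$ doubles until it reaches $\beta$, and then increases by $\beta$ at each step. Hence $\kappa_J\geq1$. Since $\dim\pi\leq|G|^{1/2}$, we get
$$N_m(\pig,x_{J+L,m})\leq C|G|^{-1/2}<1.$$
This integer is therefore zero, which means that
$$e_E(\pig)=\|\pig(A_m)\|\leq(J+L+2)\,s\leq s\,\Big(2\log_2\frac\Delta s+\frac3\beta+5\Big).$$
The constants $C$ do not depend on $\pi$, so this holds for all $\pi$ at once. Theorem \ref{MainTh} is proved. \qed

\section{Proof of Corollaries \ref{CorFree}, \ref{CorCover} and \ref{CorUnit}}\label{SecCor}

\subsection{Proof of Corollary \ref{CorFree}: strong asymptotic freeness}
Let $\Gamma$ be free on the letters $u_{j,a,b,i}$. Let $\xi_j\in\mathrm M_n(\C)\otimes\C[\Gamma]$ be given by (\ref{DefX}) with $u$ in place of $\pi(g)$, and set $z_N=P(\boldsymbol\xi,\mathbf Y_N,\mathbf Y_N^*)$. In this proof, constants do not depend on $N$.

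\medskip\noindent{\bf The free model.} We first show that the norm and the trace of $\lambda(z_N)$ converge to those of $P(\mathbf x,\mathbf y,\mathbf y^*)$. Let $u$ be a generator or the inverse of a generator. Define $c_u$ on $\ell^2(\Gamma)$ by $c_u\delta_w=\delta_{uw}$ if $uw$ is reduced, and $c_u\delta_w=0$ otherwise. Then
$$\lambda(u)=c_u+c_{u^{-1}}^*,\qquad c_u^*c_{u'}=\delta_{u,u'}(1-q_u),$$
where $q_u$ is the projection onto the words that begin with $u^{-1}$. Hence $\lambda(\xi_j)=L_j+L_j^*$, where
$$L_j=\frac1{\sqrt{2nl}}\sum_{a,b,i}\Big(\epsilon_{a,b}\otimes c_{u_{j,a,b,i}}+\epsilon_{b,a}\otimes c_{u_{j,a,b,i}^{-1}}\Big).$$
The projections $q_u$ are mutually orthogonal. Expanding the product, we get $\|L_j\|\leq1$ and, for every $Y\in\mathrm M_n(\C)$,
\begin{equation}\label{Toep}
\Big\|L_j^*(Y\otimes\mathbf 1)L_{j'}-\delta_{j,j'}\frac{\Tr Y}n\Big\|\leq\frac{\|Y\|}{2nl}.
\end{equation}

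We now argue as in Shlyakhtenko's appendix to \cite{Male}. Its lemma concerns the universal $\mathcal C^*$-algebra $\mathcal T$ generated by $\mathcal C^*(\mathbf 1,\mathbf y)$ and by elements $\ell_j$ such that $\ell_j^*\,y\,\ell_{j'}=\delta_{j,j'}\tau(y)$ for all $y\in\mathcal C^*(\mathbf 1,\mathbf y)$, where $\tau$ denotes the trace of this algebra. It states that $\mathcal T$ is the reduced free product of $\mathcal C^*(\mathbf 1,\mathbf y)$ with the algebra of $p$ free creation operators. In particular, we can take $x_j=\ell_j+\ell_j^*$.

By (\ref{Toep}) and the strong convergence of $\mathbf Y_N$, the classes of $(L_j)$ and of $\mathbf Y_N\otimes\mathbf 1$ satisfy these relations in every $\mathcal C^*$-ultraproduct over $N$. We obtain a $*$-homomorphism from $\mathcal T$ to the ultraproduct, so that $\limsup\|\lambda(z_N)\|\leq\|P(\mathbf x,\mathbf y,\mathbf y^*)\|$. Moreover, the operators $L_j^*$ vanish on $\C^n\otimes\delta_1$. Hence the limit of the states $\frac1n\Tr\otimes\langle\delta_1,\cdot\,\delta_1\rangle$ pulls back to the free product state. This gives the convergence of traces for all polynomials. The lower bound on the norm follows by faithfulness.

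\medskip\noindent{\bf Comparison with the free model.} We apply Theorem \ref{MainTh} with $E=1$ to
$$h=\mathrm{diag}\big(z_N^*z_N,\ \xi_1-2\etc\xi_p-2\big).$$
The spectrum of $\lambda(h)$ is bounded uniformly in $N$, and its maximum is $\|\lambda(z_N)\|^2$. Let $\sigma,\sigma'$ be neighbors. If $e_1(\sigma)=e_1(\sigma')=1$, there is nothing to check. Otherwise we may assume $e(\sigma)<1$, and then $\|\sigma(\xi_j)\|\leq C$ for all $j$. Since $\|\sigma(\xi_j)-\sigma'(\xi_j)\|\leq4/\sqrt{2nl}$, we get $\|\sigma(h)-\sigma'(h)\|\leq C/\sqrt{nl}$.

The assumptions therefore hold with $s=C/\sqrt{nl}$ and $\Delta=C(nl)^C$. For $N$ large, the right hand side of (\ref{MainEq}) is less than one. With high probability, for all $\pi$,
$$\|\pig(z_N)\|^2\leq\|\lambda(z_N)\|^2+C\,\frac{\log(nl)}{\sqrt{nl}}.$$
Proposition \ref{PropLower} gives the lower bound and the statement on traces. \qed

\subsection{Proof of Corollaries \ref{CorCover} and \ref{CorUnit}: graphs of large girth}
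Let $\mathcal B$ be a finite oriented graph with vertex set $V$, and let $\Gamma$ be free on letters $u_f$ indexed by its edges. For a path $c$ from $a$ to $b$, let $u_c$ be the product, from right to left, of the letters $u_f^{\pm1}$ read along $c$. We say that $h$ has \emph{range} $\ell$ if it is a linear combination of the elements $\epsilon_{b,a}\otimes u_c$ over paths of length at most $\ell$.

\begin{Lem}\label{LemGirth} Let $h$ be selfadjoint of range $\ell\geq1$, with $\|h\|_1\leq\Delta$. If $\mathcal B$ has girth at least $\gamma\geq16\ell$, then $|e(\sigma)-e(\sigma')|\leq8\ell\Delta/\gamma$ for all neighbors $\sigma,\sigma'$.
\end{Lem}
\begin{proof} We use a standard cutoff argument. Assume that $\sigma$ and $\sigma'$ differ on $u_f$. Let $|a|$ be the distance from a vertex $a$ to the set of endpoints of $f$. Set $R=\lfloor(\gamma-3)/2\rfloor-2\ell\geq\gamma/4$. By the girth assumption, the vertices with $|a|\leq R+2\ell$ span a tree.

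Let $\chi$ be the function on $V$ equal to $1$ for $|a|\leq\ell$, equal to $0$ for $|a|\geq R+\ell$, and affine in $|a|$ in between. We view it as a diagonal matrix. Then $\|h\chi-\chi h\|_1\leq\ell\Delta/R$.

Let $x\in\Spec\sigma'(h)$ be at distance $e(\sigma')$ from $\Spec\lambda(h)$, and let $\xi$ be any vector. No path of length at most $\ell$ that starts in the support of $1-\chi$ uses $f$. So $\sigma(h)$ and $\sigma'(h)$ agree on $(1-\chi)\xi$, and
\begin{equation}\label{Far}
\|(\sigma'(h)-x)(1-\chi)\xi\|\geq\big(e(\sigma')-e(\sigma)\big)\,\|(1-\chi)\xi\|.
\end{equation}
The paths of length at most $\ell$ that start in the support of $\chi$ stay in the tree. For any representation $\rho$, a unitary change of basis in each fiber makes $\rho(u_{f'})$ the identity for all the edges $f'$ of this tree. On the vectors carried by the support of $\chi$, the operator $\rho(h)-x$ then becomes $M\otimes\mathbf 1$, where the rectangular scalar matrix $M$ does not depend on $\rho$. The choice $\rho=\lambda$ shows that $\|M\zeta\|\geq e(\sigma')\|\zeta\|$ for all $\zeta$. The choice $\rho=\sigma'$ then gives
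\begin{equation}\label{Near}
\|(\sigma'(h)-x)\chi\xi\|\geq e(\sigma')\,\|\chi\xi\|.
\end{equation}

Now take a unit vector $\xi$ with $\|(\sigma'(h)-x)\xi\|\leq\varepsilon$. The left hand sides of (\ref{Far}) and (\ref{Near}) are at most $\varepsilon+\ell\Delta/R$. One of the vectors $\chi\xi$ and $(1-\chi)\xi$ has norm at least $1/2$. Letting $\varepsilon\to0$, we get $e(\sigma')-e(\sigma)\leq2\ell\Delta/R\leq8\ell\Delta/\gamma$, and we conclude by symmetry.
\end{proof}

\noindent For such an $h$, Theorem \ref{MainTh} shows that with high probability, for all $\pi$,
\begin{equation}\label{EqGirth}
e(\pig)\leq C_r\,\ell\,\Delta\,\frac{\log\gamma}\gamma.
\end{equation}
This also holds when $2\leq\gamma<16\ell$, since the excess is always at most $2\Delta$.

\medskip\noindent For Corollary \ref{CorCover}, let $h$ be the sum of the elements $\epsilon_{b,a}\otimes u_f+\epsilon_{a,b}\otimes u_f^{-1}$ over the edges $f$ from $a$ to $b$. It has range $1$, and $\|h\|_1\leq d$. The new eigenvalues of the cover are the eigenvalues of the matrices $\pig(h)$. The operator $\lambda(h)$ is the adjacency operator of a cover of $\mathcal B$ with vertex set $V\times\Gamma$. This cover has no cycle, because the word $u_c$ of a non backtracking path is reduced. It is thus a disjoint union of copies of the universal covering tree, and (\ref{EqGirth}) is the claimed bound.

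\medskip\noindent For Corollary \ref{CorUnit}, let $\mathcal B$ be the Schreier graph of the action. Set $w_i=\sum_a\epsilon_{v_ia,a}\otimes u_{i,a}$ and $z=P(\mathbf w,\mathbf w^*)$. For the same reason as above, the operators $\lambda(w_i)$ come from a free action of the free group of rank $d$ on $V\times\Gamma$. Hence $\|\lambda(z)\|=\|P(\mathbf v,\mathbf v^*)\|$. If this norm is zero, then $z=0$ and there is nothing to prove. Otherwise, note that the range of $h=z^*z$ and $\|h\|_1$ are bounded in terms of $P$, because $\|w_i\|_1=1$. The upper bound follows from (\ref{EqGirth}) by taking square roots, and the lower bound follows from Proposition \ref{PropLower}. \qed

\begin{thebibliography}{99}\small

\bibitem{AR} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5 (1994).

\bibitem{BC19} C. Bordenave and B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. \emph{Ann. of Math.} 190 (2019).

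\bibitem{BC24} C. Bordenave and B. Collins. Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations. \emph{Invent. Math.} 237 (2024).

\bibitem{Bor} A. Borel. On free subgroups of semisimple groups. \emph{Enseign. Math.} 29 (1983).

\bibitem{BG} J. Bourgain and A. Gamburd. Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$. \emph{Ann. of Math.} 167 (2008).

\bibitem{BvH} T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem{BGGT12} E. Breuillard, B. Green, R. Guralnick and T. Tao. Strongly dense free subgroups of semisimple algebraic groups. \emph{Israel J. Math.} 192 (2012).

\bibitem{BGGT15} E. Breuillard, B. Green, R. Guralnick and T. Tao. Expansion in finite simple groups of Lie type. \emph{J. Eur. Math. Soc.} 17 (2015).

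\bibitem{BGL} E. Breuillard, R. Guralnick and M. Larsen. Strongly dense free subgroups of semisimple algebraic groups II. \emph{J. Algebra} (2024).

\bibitem{Cas} E. Cassidy. Random permutations acting on $k$-tuples have near-optimal spectral gap for $k=\mathrm{poly}(n)$. Preprint, 2024.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel. A new approach to strong convergence. \emph{Ann. of Math.} 203 (2026).

\bibitem{CGV} C.-F. Chen, J. Garza-Vargas and R. van Handel. A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593.

\bibitem{CM} B. Collins and C. Male. The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

\bibitem{Fri91} J. Friedman. On the second eigenvalue and random walks in random $d$-regular graphs. \emph{Combinatorica} 11 (1991).

\bibitem{Fri08} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195 (2008).

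\bibitem{GHSSV} A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev and B. Vir\'ag. On the girth of random Cayley graphs. \emph{Random Structures Algorithms} 35 (2009).

\bibitem{Glu} D. Gluck. Sharper character value estimates for groups of Lie type. \emph{J. Algebra} 174 (1995).

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).

\bibitem{LR} J. Lafferty and D. Rockmore. Fast Fourier analysis for $\mathrm{SL}_2$ over a finite field and related numerical experiments. \emph{Experiment. Math.} 1 (1992).

\bibitem{LS} V. Landazuri and G. Seitz. On the minimal degrees of projective representations of the finite Chevalley groups. \emph{J. Algebra} 32 (1974).

\bibitem{LP} M. Larsen and R. Pink. Finite subgroups of algebraic groups. \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{Mag} M. Magee. Strong convergence of unitary and permutation representations of discrete groups. arXiv:2503.21619.

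\bibitem{MdlS} M. Magee and M. de la Salle. Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations. Preprint, 2024.

\bibitem{Male} C. Male. The norm of polynomials in large random and deterministic matrices. With an appendix by D. Shlyakhtenko. \emph{Probab. Theory Related Fields} 154 (2012).

\bibitem{MOP} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. \emph{Proceedings of STOC}, 2020.

\bibitem{OW} R. O'Donnell and X. Wu. Explicit near-fully X-Ramanujan graphs. arXiv:2009.02595.

\bibitem{RS} I. Rivin and N. T. Sardari. Quantum chaos on random Cayley graphs of $\mathrm{SL}_2[\mathbb Z/p\mathbb Z]$. \emph{Exp. Math.} 28 (2019).

\bibitem{SX} P. Sarnak and X. Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} 64 (1991).

\bibitem{vH} R. van Handel. The strong convergence phenomenon. \emph{Current Developments in Mathematics}, 2025.

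\bibitem{Voi} D. Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104 (1991).

\end{thebibliography}

\end{document}
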